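\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{asp}{Assumption}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}

\title[Toda and Lennard-Jones chains between heat baths]{Steady states and dissociation for Toda and Lennard-Jones chains between two heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A chain of particles whose ends are attached to heat baths at different temperatures is the basic microscopic model of heat conduction. For chains of arbitrary length, the known existence theorems for a steady state require the interaction to behave at infinity like a homogeneous function of degree at least two. This excludes the Toda, Morse and Lennard-Jones potentials, whose bonds can break.

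We settle the existence problem for these chains, both under positive pressure and between fixed walls. In each case there is a unique steady state, and it is approached exponentially fast. The number of particles, their masses and the two temperatures are arbitrary. Under pressure the result holds for general potentials with a repulsive core and bounded attraction. Under tension the three chains have no steady state.

The proof for chains under pressure regards a broken bond as an extinct species, and adapts the method of invasion rates that Hening and Nguyen developed for stochastic population models.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider a chain of particles that obey Newton's equations, with the first and the last particle attached to heat baths. When the temperatures of the baths differ, the Gibbs measure is no longer stationary. The study of heat currents and of Fourier's law starts from the premise that some other stationary distribution, a \emph{non-equilibrium steady state}, exists and attracts all initial conditions (\cite{BLR,LLP,Dhar}). This premise is hard to justify, because friction acts on two particles only and has to remove energy stored anywhere in the chain.

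The harmonic chain was solved in \cite{RLL}. Steady states for anharmonic chains were constructed in \cite{EPR} for asymptotically quadratic potentials, and in \cite{EH} for potentials of polynomial growth. Exponential convergence was proved in \cite{RT}, Langevin baths were treated in \cite{Car}, and the theory was extended to networks in \cite{CEHR}. In all of these works the interaction grows polynomially, and at least quadratically, in every direction. Outside this class there are results for three strongly pinned oscillators (\cite{HM}) and for three or four rotors (\cite{CEP,CE}). Singular potentials have been handled when every particle is attached to a bath (\cite{CG,HeM}).

Interatomic potentials are not of polynomial type. They are very stiff under compression, while their force under extension is bounded, so that a bond can open without limit. The standard examples are the Toda, Morse and Lennard-Jones potentials, and heat conduction in these chains has been simulated extensively (\cite{Hat,LLP,SK,GS}). To our knowledge, it has remained open whether such a chain of general length has a steady state at unequal temperatures.

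There are three obstacles. First, the high-energy limit is a system of hard rods, whose motion is not determined at multiple collisions. Second, a broken chain can have fragments that touch neither bath. Third, when the energy is stored in a long bond, the friction removes energy at a bounded rate, comparable to the rate at which the noise supplies it. The arguments of \cite{RT,Car,CEHR} need the first rate to be much larger than the second.

In this paper we prove existence, uniqueness and exponential convergence for such chains under any positive pressure, and also between fixed walls. We then show that a chain under tension has no steady state.

The guiding idea comes from population dynamics. Hening and Nguyen \cite{HN} prove that interacting species coexist if a weighted sum of their invasion rates is positive in every stationary regime in which some species are absent. They use a compactness argument to obtain a negative drift over a long time, and then pass to a small exponential moment to get a Lyapunov function. Their work builds on \cite{Hof,SBA}, and the last step is due to Bena\"im \cite{Ben}. Related methods have since been applied to fluid models and stochastic PDE (\cite{CZH,BBP,FS,HS}). We apply this scheme to the bonds of the chain.

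Three further ideas are borrowed. The use of the exponential of the energy together with a high-energy rescaling comes from \cite{RT}. Time horizons that depend on the initial state come from the theory of fluid limits (\cite{MT94,Dai}). Our proof of irreducibility follows \cite{Hai}. The new ingredient is Lemma \ref{l:close}, which computes the sum of the invasion rates without identifying the limiting dynamics.

Section \ref{s:results} describes the model and states the theorems, and Section \ref{s:ex} applies them to the classical potentials. Section \ref{s:prep} contains general facts about the process, which are proved in the Appendix. Steady states are constructed in Section \ref{s:pers}, and their absence is proved in Section \ref{s:ext}.

\subsection{Notation and Results}\label{s:results}

Fix $n\geq1$. The particles $i=0,\dots,n$ have masses $m_i>0$, positions $q_i\in\R$ and velocities $v_i$. For $1\le i\le n$, bond $i$ has length $r_i=q_i-q_{i-1}$ and potential $U_i:(a_i,\infty)\to\R$, where $-\infty\le a_i<\infty$.

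The index $b$ always ranges over the two ends $\{0,n\}$. The bath at $b$ has friction $\gamma_b>0$ and temperature $T_b>0$. We write $w_b=\sqrt{2\gamma_bT_b}\,B_b$, where $B_0,B_n$ are independent standard Brownian motions. The chain with \emph{free ends} is the system
\begin{equation}\label{e:sys}
\begin{aligned}
dr_i&=(v_i-v_{i-1})\,dt,\\
m_i\,dv_i&=\big(U_{i+1}'(r_{i+1})-U_i'(r_i)\big)\,dt+\one_{\{i\in\{0,n\}\}}\big(-\gamma_iv_i\,dt+dw_i\big),
\end{aligned}
\end{equation}
with the convention $U_0'=U_{n+1}'=0$. The solution $X(t)=(r(t),v(t))$ takes values in $\X=\prod_{i=1}^n(a_i,\infty)\times\R^{n+1}$. We put
\[
H=\sum_{i=0}^n\frac{m_iv_i^2}{2}+\sum_{i=1}^nU_i(r_i),\qquad L=\sum_{i=1}^nr_i,\qquad \Gamma=\frac1{\gamma_0}+\frac1{\gamma_n}.
\]

\begin{rmk}
A chain with pair potentials $V_i$, compressed by a constant force $P$ at each end, corresponds to $U_i(r)=V_i(r)+Pr$. Indeed, the linear terms cancel in the equation of every interior particle. We call $P$ the \emph{pressure}. The case $P<0$ is a chain under tension.
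\end{rmk}

All potentials in this paper satisfy the next condition.

\begin{asp}\label{a:basic}
For every bond $i$:
\begin{itemize}
\item[(1)] $U_i$ is $C^\infty$, and for every $r$ there is $k\geq2$ with $U_i^{(k)}(r)\neq0$;
\item[(2)] $U_i(r)\to\infty$ and $U_i'(r)\to-\infty$ as $r\downarrow a_i$;
\item[(3)] $\limsup_{r\to\infty}|U_i'(r)|<\infty$.
\end{itemize}
\end{asp}

Part (1) lets the noise propagate along the chain. Part (2) describes a repulsive core, with no restriction on its steepness, and part (3) says that the attraction is bounded. No convexity is assumed, and different bonds may have different potentials.

\begin{deff}\label{d:pers}
The chain is \emph{exponentially persistent} if it has a unique invariant probability measure $\pi^*$, and there are $\theta_1,\theta_2,c,C>0$ such that $\int e^{\theta_1H}d\pi^*<\infty$ and
\[
\sup_{|g|\le e^{\theta_1H}}\Big|\E_xg(X(t))-\int g\,d\pi^*\Big|\le Ce^{\theta_2H(x)-ct},\qquad x\in\X,\ t\geq0.
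\]
\end{deff}

In particular, the law of such a chain converges exponentially fast in total variation. The condition for persistence is that long bonds pull inwards.

\begin{asp}\label{a:pers}
$P_*:=\min_i\liminf_{r\to\infty}U_i'(r)>0$.
\end{asp}

\begin{thm}\label{t:pers}
Under Assumptions \ref{a:basic} and \ref{a:pers}, the chain with free ends is exponentially persistent, for every $n$ and all positive masses, frictions and temperatures.
\end{thm}

\begin{rmk}
Here is the heuristic behind the proof. Let $U_i=V_i+Pr$ with $V_i'(\infty)=0$, and put $x_i=e^{-r_i}$. Then
\[
dx_i=x_i(v_{i-1}-v_i)\,dt.
\]
This is a population equation, and species $i$ is absent when bond $i$ is broken. Its invasion rate is the mean speed at which the bond closes.

A single invasion rate can have any value, because a detached fragment can travel at any velocity. The sum of the rates, however, is the mean of $v_0-v_n$. If the chain is broken anywhere, each end fragment feels only the pressure and its own bath. The two end fragments therefore drift inwards with speeds $P/\gamma_0$ and $P/\gamma_n$, and the sum of the invasion rates is $\Gamma P$.

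So for $P>0$ the criterion of \cite{HN} holds with equal weights. It suggests the Lyapunov function
\[
\frac{e^{\theta H}}{\prod_ix_i^{\theta\Lambda}}=e^{\theta(H+\Lambda L)},
\]
where $\Lambda$ is so large that the shortening of the chain outweighs the heating.

The theorems of \cite{HN} do not apply directly. The noise is degenerate, and their tightness condition fails because a detached fragment keeps its energy forever. We therefore average over a time of order $\sqrt H$ instead of a fixed time.
\end{rmk}

The chain with \emph{fixed walls} has two additional immobile particles at $q_{-1}=0$ and $q_{n+1}=\ell$, and two additional bonds of lengths $r_0=q_0$ and $r_{n+1}=\ell-q_n$. It is given by \eqref{e:sys} with $U_0=\dots=U_{n+1}=V$ for a single potential $V:(a,\infty)\to\R$. In this case
\[
\X=\Big\{r\in(a,\infty)^{n+2}:\ \sum_{j=0}^{n+1}r_j=\ell\Big\}\times\R^{n+1},
\]
and $H$ includes all $n+2$ bonds. We write $f\asymp g$ if $f/g$ stays between two positive constants.

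\begin{asp}\label{a:wall}
The potential $V$ satisfies Assumption \ref{a:basic} and one of the following:
\begin{itemize}
\item[(i)] $a=0$, $\ell>0$, and $-V'(r)\asymp r^{-\nu-1}$ as $r\downarrow0$, for some $\nu>1$;
\item[(ii)] $a=-\infty$, and $-V'(r)\asymp e^{-\beta r}$ as $r\to-\infty$, for some $\beta>0$.
\end{itemize}
\end{asp}

\begin{thm}\label{t:wall}
Under Assumption \ref{a:wall}, the chain with fixed walls is exponentially persistent, for every $n$ and all positive masses, frictions and temperatures.
\end{thm}

Our last result concerns chains that fall apart.

\begin{thm}\label{t:ext}
Consider the chain with free ends under Assumption \ref{a:basic}. It has no invariant probability measure in either of the following cases.
\begin{itemize}
\item[(i)] For all $i$ we have $U_i(r)=V_i(r)+Pr$, where $P<0$ and $V_i'(r)=O(r^{-1-\varepsilon})$ as $r\to\infty$ for some $\varepsilon>0$. In this case, moreover,
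\[
\PP_x\Big\{\liminf_{t\to\infty}\frac{r_i(t)}t>0,\ i=1,\dots,n\Big\}>0,\qquad x\in\X.
\]
\item[(ii)] For some $j$ we have $U_j'<0$ on all of $(a_j,\infty)$.
\end{itemize}
\end{thm}

\begin{rmk}
We do not decide the borderline case $P=0$ for potentials with an attractive part. Our proofs use compactness, so they do not show how the rate of convergence depends on $n$. They also do not apply to rotors or to the strongly pinned chains of \cite{HM}.
\end{rmk}

\section{Examples}\label{s:ex}

The potentials below are real analytic and not affine, so part (1) of Assumption \ref{a:basic} holds. The other parts can be read off from the formulas.

\begin{example}[Toda chain]
Let $V(r)=e^{-r}$ on $\R$. If $P>0$, Theorem \ref{t:pers} applies to $U=V+Pr$. If $P\le0$, then $U'<0$ and Theorem \ref{t:ext}(ii) applies. Hence the Toda chain has a steady state if and only if $P>0$, whatever the temperatures. This is also the condition under which its Gibbs measure can be normalized.

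The customary form $U(r)=e^{-r}+r-1$ corresponds to $P=1$. Between walls, Theorem \ref{t:wall} applies for every $\ell\in\R$. Since the masses are arbitrary, these statements include the non-integrable diatomic chain studied in \cite{Hat}.
\end{example}

\begin{example}[Lennard-Jones chain]
Let $V(r)=r^{-12}-2r^{-6}$ on $(0,\infty)$. The chain is exponentially persistent for every $P>0$, however small. For every $P<0$ it has no steady state, and all of its bonds break with positive probability. Between walls, Assumption \ref{a:wall}(i) holds with $\nu=12$, so the chain is exponentially persistent at every density.
\end{example}

\begin{example}[Morse chain]
Let $V(r)=e^{-2r}-2e^{-r}$ on $\R$. The conclusions are those of the previous example. Between walls, Assumption \ref{a:wall}(ii) holds with $\beta=2$.
\end{example}

\begin{example}[Disordered chains]
Choose the masses arbitrarily, and let each $V_i$ be a Toda, Morse or Lennard-Jones potential with its own parameters. By Theorem \ref{t:pers}, the resulting chain is exponentially persistent under any positive pressure.
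\end{example}

\section{Energy balance, exponential moments and irreducibility}\label{s:prep}

The results of this section hold for both boundary conditions. The letter $C$ denotes constants that may change from line to line.

By Assumption \ref{a:basic} there is $K\geq0$ such that
\begin{equation}\label{e:K}
U_i'\le K\quad\text{for all }i.
\end{equation}
Also, if $a_i=-\infty$, then $U_i(r)/|r|\to\infty$ as $r\to-\infty$. For free ends, it follows that
\[
W:=H+\Lambda L
\]
has compact sublevel sets in $\X$ when $\Lambda$ is large enough. Under Assumption \ref{a:pers} this is true for every $\Lambda\geq0$. In that case, once $\Lambda$ is fixed, we add constants to the potentials so that
\begin{equation}\label{e:comp}
U_i\geq0,\qquad \tfrac12H\le W\le C(1+H).
\end{equation}
For fixed walls we take $\Lambda=0$. Adding an affine function to $V$ does not change the dynamics between walls, and changes $H$ by a constant. We may thus assume \eqref{e:comp} there as well, and $H$ has compact sublevel sets.

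Define
\[
h=\sum_b\frac{\gamma_bT_b}{m_b},\qquad \alpha=\frac1{2\max_bT_b},\qquad C_\Lambda=h+\Lambda^2\Gamma,
\]
\[
D(t)=\sum_b\gamma_b\int_0^tv_b^2\,ds,\qquad M(t)=\sum_b\int_0^tv_b\,dw_b.
\]
Thus $D(t)$ is the energy removed by friction up to time $t$.

\begin{lm}\label{l:energy}
Let $\Lambda\geq0$ be such that $W$ has compact sublevel sets. For every $x\in\X$ the system \eqref{e:sys} has a unique global strong solution with $X(0)=x$. For $t,u\geq0$ and $0\le\theta\le\alpha$,
\begin{gather}
H(X(t))=H(x)+ht-D(t)+M(t),\label{e:bal}\\
\Lambda\,|L(X(t))-L(x)|\le\tfrac14D(t)+\Lambda^2\Gamma t,\label{e:len}\\
\PP_x\big\{|M(s)|>\tfrac12D(s)+u\text{ for some }s\geq0\big\}\le2e^{-\alpha u},\label{e:mart}\\
\E_xe^{\theta W(X(t))}\le e^{\theta C_\Lambda t}e^{\theta W(x)}.\label{e:mom}
\end{gather}
\end{lm}

We write $\mathcal P_t$ for the transition kernel, and use the terminology of \cite{MT}.

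\begin{lm}\label{l:irr}
For every $x\in\X$ and every nonempty open $O\subset\X$ there is an integer $k\geq1$ with $\mathcal P_k(x,O)>0$. The Markov chain $(X(k))_{k\geq0}$ is $\psi$-irreducible and aperiodic, and all compact subsets of $\X$ are petite for it.
\end{lm}

\begin{lm}\label{l:drift}
Suppose that $W$ has compact sublevel sets and that \eqref{e:comp} holds. Let $\tau:\X\to\{1,2,\dots\}$ be measurable, with $\tau\le C(1+\sqrt H)$. Suppose that there are $\theta\in(0,\alpha]$ and $E_1$ such that
\begin{equation}\label{e:drift}
\E_xe^{\theta W(X(\tau(x)))}\le e^{-\theta\tau(x)/2}e^{\theta W(x)}\quad\text{whenever }H(x)>E_1.
\end{equation}
Then the chain is exponentially persistent.
\end{lm}

These three lemmas are proved in Appendix \ref{s:app}.

We will also use two standard facts about functions on a bounded interval. The first is that bounded subsets of $W^{1,1}$ are precompact in $L^1$. The second is that the derivative of an absolutely continuous function vanishes almost everywhere on each of its level sets. Applying the second fact twice gives
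\begin{equation}\label{e:level}
Y\in W^{2,1}_{\rm loc}\quad\Longrightarrow\quad \ddot Y=0\ \text{ almost everywhere on }\{Y=0\}.
\end{equation}

\section{Persistence}\label{s:pers}

Both lemmas in this section are deterministic. In them, a \emph{solution} means a solution of the integral form of \eqref{e:sys}, where $w_0,w_n$ are arbitrary continuous functions vanishing at $0$.

\subsection{Free ends}

Suppose that Assumptions \ref{a:basic} and \ref{a:pers} hold. Set
\begin{equation}\label{e:const}
\rho=\frac{\Gamma P_*}2,\qquad \Lambda=\frac{h+2}{\rho},\qquad A=4(h+2+\Lambda^2\Gamma),
\end{equation}
and normalize the potentials as in \eqref{e:comp}.

The next lemma plays the role of the averaging lemma in \cite[Section 4]{HN}. It says that a chain of high energy either dissipates a lot or becomes shorter.

\begin{lm}\label{l:close}
There are $\delta,E_0>0$ with the following property. Let $E\geq E_0$ and $\tau=\lceil\sqrt E\,\rceil$, and let $X$ be a solution on $[0,\tau]$ such that
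\begin{equation}\label{e:hyp}
\tfrac12E\le H(X(t))\le2E,\qquad |w_b(t)|\le\delta\tau,\qquad D(\tau)\le A\tau
\end{equation}
for all $t\le\tau$ and both $b$. Then
\[
L(X(\tau))-L(X(0))\le-\rho\tau.
\]
\end{lm}

\begin{proof}
If the lemma fails, there is a sequence of solutions, indexed by $k$, that satisfy \eqref{e:hyp} with $E=E_k\to\infty$ and $\delta=\delta_k\to0$, and that violate the conclusion. We omit the index $k$ from $\tau$ and from the unscaled variables.

\smallskip
\noindent\emph{Step 1: rescaling.}
Put $q_0(t)=\int_0^tv_0$ and $q_i=q_0+r_1+\dots+r_i$. For $s\in[0,1]$ define
\[
Q_i^k(s)=\frac{q_i(\tau s)}{\tau^2},\qquad u_b^k(s)=v_b(\tau s),\qquad f_j^k(s)=U_j'(r_j(\tau s)).
\]
The bound $H\le2\tau^2$ gives $|v_i|\le C\tau$. By Assumption \ref{a:pers} it also gives $r_j\le C\tau^2$, and by Assumption \ref{a:basic}(2) it gives $r_j\geq-o(\tau^2)$. Since $\dot Q_i^k(s)=v_i(\tau s)/\tau$, the functions $Q_i^k$ are uniformly bounded and uniformly Lipschitz. The bound on $D(\tau)$ says that $\sum_b\gamma_b\|u_b^k\|_{L^2}^2\le A$.

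After passing to a subsequence, $Q_i^k\to Q_i$ uniformly and $u_b^k\rightharpoonup u_b$ weakly in $L^2(0,1)$. The limits satisfy
\[
R_j:=Q_j-Q_{j-1}\geq0.
\]
Since $\dot Q_b^k=u_b^k/\tau\to0$ in $L^2$, we have $Q_0\equiv0$ and $Q_n\equiv\ell_*$ for a constant $\ell_*\geq0$.

For $1\le j\le n$ let $Y_j^k=\sum_{i<j}m_iQ_i^k$, and let $Y_j$ be its limit. Adding the equations of the particles $0,\dots,j-1$ and dividing by $\tau$, we obtain
\begin{equation}\label{e:momentum}
\dot Y_j^k(s)=\dot Y_j^k(0)+\int_0^s\big(f_j^k-\gamma_0u_0^k\big)\,ds'+\frac{w_0(\tau s)}{\tau}.
\end{equation}
The last term tends to $0$ uniformly. Taking $s=1$ shows that $\int_0^1f_j^k$ is bounded. By \eqref{e:K} we have $|f_j^k|\le2K-f_j^k$, so there is $C_1>0$ such that
\begin{equation}\label{e:L1}
\sum_{j=1}^n\|f_j^k\|_{L^1}\le C_1\quad\text{for all }k.
\end{equation}

\smallskip
\noindent\emph{Step 2: the limiting chain is broken, that is, $\ell_*>0$.}
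Suppose that $\ell_*=0$. Then all the $Q_i$ vanish identically.

By \eqref{e:momentum} and \eqref{e:L1}, $\dot Y_j^k$ is the sum of a bounded sequence in $W^{1,1}$ and a sequence that tends to $0$ uniformly. It is therefore precompact in $L^1$. It converges to $0$ in the sense of distributions, and hence in $L^1$. Taking differences in $j$, we get $\dot Q_i^k\to0$ in $L^1$ for $i<n$, and we already know this for $i=n$. Thus the kinetic energy at time $\tau s$, divided by $\tau^2$, tends to $0$ in measure on $[0,1]$.

Choose $a_j'>a_j$ such that $U_j'<-2C_1$ on $(a_j,a_j')$. By \eqref{e:L1}, the set of $s$ for which $\sum_j|f_j^k(s)|\le2C_1$ has measure at least $1/2$. For such $s$ we have $r_j\geq a_j'$ at time $\tau s$. Since $R_j\equiv0$, \eqref{e:K} then gives
\[
U_j(r_j)\le U_j(a_j')+K(r_j-a_j')=o(\tau^2),
\]
uniformly on this set. Consequently, for large $k$ there is a time at which $H<E/2$. This contradicts \eqref{e:hyp}.

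\smallskip
\noindent\emph{Step 3: the ends move inwards.}
Let $O_j=\{s\in(0,1):R_j(s)>0\}$. On a compact subset of $O_j$ we have $r_j(\tau s)\to\infty$ uniformly, and so
\[
P_*-o(1)\le f_j^k\le K
\]
there. By \eqref{e:momentum}, $f_j^k$ converges in the sense of distributions to $\ddot Y_j+\gamma_0u_0$. Hence
\begin{equation}\label{e:open}
P_*\le\ddot Y_j+\gamma_0u_0\le K\quad\text{on }O_j.
\end{equation}
In particular $Y_j\in W^{2,2}_{\rm loc}(O_j)$. From \eqref{e:level} and \eqref{e:open} we deduce that $\gamma_0u_0\geq P_*$ almost everywhere on $O_j\cap\{Y_j=0\}$.

These $n$ sets cover $(0,1)$. Indeed, $\sum_jR_j(s)=\ell_*>0$, so there is a smallest $j$ with $R_j(s)>0$. For this $j$ we have $Q_0(s)=\dots=Q_{j-1}(s)=0$, and thus $Y_j(s)=0$. It follows that $u_0\geq P_*/\gamma_0$ almost everywhere.

The same argument applies at the other end. There we use $\tilde Y_j=\sum_{i\geq j}m_i(Q_i-\ell_*)$, which satisfies $P_*\le-\ddot{\tilde Y}_j-\gamma_nu_n\le K$ on $O_j$, and the largest $j$ with $R_j(s)>0$. This gives $u_n\le-P_*/\gamma_n$ almost everywhere. Therefore
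\[
\frac{L(X(\tau))-L(X(0))}{\tau}=\int_0^1(u_n^k-u_0^k)\,ds\longrightarrow\int_0^1(u_n-u_0)\,ds\le-2\rho.
\]
The left side was assumed to exceed $-\rho$ for every $k$, which is a contradiction.
\end{proof}

As in \cite[Section 4]{HN}, we now pass from the decrease of $W$ to the contraction of $e^{\theta W}$ for small $\theta$. Since our time horizon is unbounded, we need the exceptional event to have exponentially small probability.

\begin{prop}\label{p:free}
Let $\tau(x)=\max\{1,\lceil\sqrt{H(x)}\,\rceil\}$. There are $\theta\in(0,\alpha]$ and $E_1$ for which \eqref{e:drift} holds.
\end{prop}

\begin{proof}
Write $E=H(x)$ and $\tau=\tau(x)$, and let
\[
\Delta L=L(X(\tau))-L(x),\qquad G=W(X(\tau))-W(x).
\]
With $\delta$ as in Lemma \ref{l:close}, consider the event
\[
\G=\Big\{|w_b(t)|\le\delta\tau\ \text{ and }\ |M(t)|\le\tfrac12D(t)+\tau\ \text{ for all }t\le\tau\text{ and both }b\Big\}.
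\]
By \eqref{e:mart} and the exponential maximal inequality for Brownian motion,
\begin{equation}\label{e:bad}
\PP_x(\G^c)\le6e^{-c_0\tau},\qquad c_0=\min\Big\{\alpha,\ \frac{\delta^2}{4\max_b\gamma_bT_b}\Big\}.
\end{equation}

We claim that $G\le-\tau$ on $\G$ when $E$ is large. By \eqref{e:bal}, on $\G$ we have
\begin{equation}\label{e:G}
G\le(h+1)\tau-\tfrac12D(\tau)+\Lambda\Delta L.
\end{equation}
If $D(\tau)>A\tau$, then \eqref{e:len} and \eqref{e:const} give
\[
G\le(h+1+\Lambda^2\Gamma)\tau-\tfrac14A\tau=-\tau.
\]
If $D(\tau)\le A\tau$, then \eqref{e:bal} gives
\[
|H(X(t))-E|\le(h+1+\tfrac32A)\tau\le\tfrac12E,\qquad t\le\tau,
\]
provided that $E$ is large. So Lemma \ref{l:close} applies and $\Delta L\le-\rho\tau$. Now \eqref{e:G} and \eqref{e:const} yield $G\le(h+1-\Lambda\rho)\tau=-\tau$. This proves the claim.

Choose $\theta\in(0,\alpha/2]$ with $\theta(C_\Lambda+1)\le c_0/2$. By the claim, the Cauchy--Schwarz inequality, \eqref{e:mom} and \eqref{e:bad},
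\begin{align*}
\E_xe^{\theta G}&\le e^{-\theta\tau}+\big(\E_xe^{2\theta G}\big)^{1/2}\,\PP_x(\G^c)^{1/2}\\
&\le e^{-\theta\tau}+\sqrt6\,e^{\theta C_\Lambda\tau-c_0\tau/2}\le4e^{-\theta\tau}.
\end{align*}
For large $E$ the last expression is at most $e^{-\theta\tau/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pers}]
Combine Proposition \ref{p:free} with Lemma \ref{l:drift}.
\end{proof}

\subsection{Fixed walls}

Suppose now that Assumption \ref{a:wall} holds, and recall that $W=H$ and $V\geq0$. No bond can open at bounded energy, so the term $\Lambda L$ is not needed. The argument of Step 3 above will show instead that the dissipation is always large at high energy.

\begin{lm}\label{l:wall}
For all $A,N>0$ there is $E_0$ with the following property. If $E\geq E_0$, and $X$ is a solution on $[0,1]$ with $E/2\le H(X(t))\le2E$ and $|w_b(t)|\le N$ for all $t\le1$ and both $b$, then $D(1)>A$.
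\end{lm}

\begin{proof}
If the lemma fails, there is a sequence of such solutions with $E=E_k\to\infty$ and $D(1)\le A$.

\smallskip
\noindent\emph{Step 1: rescaling.}
In the two cases of Assumption \ref{a:wall}, put
\[
(\lambda,\sigma,\ell_*)=
\begin{cases}
(1,\ 0,\ \ell)&\text{in case (i)},\\
(\beta^{-1}\log E,\ 1,\ n+2)&\text{in case (ii)}.
\end{cases}
\]
Let $\tau=\lambda/\sqrt E$, which tends to $0$, and fix $S>0$ with $S^2>4\ell_*^2\sum_im_i$.

For large $k$, the interval $[0,1]$ contains at least $1/(2S\tau)$ non-overlapping intervals of length $S\tau$. On one of them, say $[t_0,t_0+S\tau]$, the function $D$ increases by at most $2AS\tau$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:still}
q_0\text{ and }q_n\text{ vary by }O(\tau)\text{ on }[t_0,t_0+S\tau].
\end{equation}
For $s\in[0,S]$, $-1\le i\le n+1$ and $0\le j\le n+1$, define
\[
Q_i^k(s)=\frac{q_i(t_0+\tau s)}{\lambda}+(i+1)\sigma,\qquad f_j^k(s)=\frac\lambda E\,V'\big(r_j(t_0+\tau s)\big).
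\]
Then $\dot Q_i^k=v_i/\sqrt E$ is bounded. The bound $V(r_j)\le2E$ gives $Q_j^k-Q_{j-1}^k=r_j/\lambda+\sigma\geq-o(1)$. Along a subsequence, $Q_i^k\to Q_i$ uniformly, where
\[
Q_{-1}=0,\qquad Q_{n+1}=\ell_*,\qquad R_j:=Q_j-Q_{j-1}\geq0.
\]
By \eqref{e:still}, $Q_0$ and $Q_n$ are constant. The equations of motion become
\begin{equation}\label{e:wmom}
m_i\dot Q_i^k(s)=m_i\dot Q_i^k(0)+\int_0^s(f_{i+1}^k-f_i^k)\,ds'+o(1),\qquad 0\le i\le n,
\end{equation}
uniformly in $s$. The error consists of the friction and noise terms divided by $\sqrt E$.

By \eqref{e:K} we have $f_j^k\le K\lambda/E\to0$. Moreover, $f_j^k\to0$ uniformly on compact subsets of $O_j=\{s\in[0,S]:R_j(s)>0\}$. Indeed, on such a set $V'(r_j)$ is bounded in case (i), and is $O(E^{1-c})$ for some $c>0$ in case (ii).

The sets $O_j$ cover $[0,S]$. So $[0,S]$ is a finite union of compact intervals, on each of which some $f_j^k$ tends to $0$ uniformly. On such an interval, \eqref{e:wmom} bounds the integrals of all the other $f_i^k$. Together with the upper bound on $f_i^k$, this shows that every $f_i^k$ is bounded in $L^1(0,S)$.

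Along a further subsequence, $f_j^k\,ds$ converges weakly to a finite signed measure $\phi_j$ that vanishes on $O_j$. From \eqref{e:wmom} we obtain
\begin{equation}\label{e:wlim}
m_i\ddot Q_i=\phi_{i+1}-\phi_i\ \text{ on }(0,S),\qquad \dot Q_i^k\to\dot Q_i\ \text{ in }L^1(0,S).
\end{equation}

\smallskip
\noindent\emph{Step 2: the walls exert no force in the limit.}
By the $L^1$ bound, there is a time in $[t_0,t_0+S\tau]$ at which $|V'(r_0)|\le CE/\lambda$.

In case (i) this implies $r_0\geq cE^{-1/(\nu+1)}$ at that time, for some $c>0$. Since $\nu>1$, this lower bound is much larger than $\tau=E^{-1/2}$. By \eqref{e:still}, it holds on the whole interval with $c/2$ in place of $c$. In case (ii), \eqref{e:still} shows that $1+e^{-\beta r_0}$ varies by a bounded factor on the interval. In both cases $f_0^k$ is uniformly bounded, and so $\phi_0\in L^\infty$.

If the constant $R_0=Q_0$ is positive, then $\phi_0=0$. Suppose instead that $Q_0=0$. For $1\le j\le n+1$ let $Y_j=\sum_{0\le i<j}m_iQ_i$. By \eqref{e:wlim}, $\ddot Y_j=-\phi_0$ on $O_j\cap(0,S)$. By \eqref{e:level}, $\phi_0=0$ almost everywhere on $O_j\cap\{Y_j=0\}$. These sets cover $[0,S]$, as one sees by taking the smallest $j$ with $R_j(s)>0$. Thus $\phi_0=0$ in both cases. By symmetry, $\phi_{n+1}=0$.

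\smallskip
\noindent\emph{Step 3: the virial identity.}
Fix $B>0$. Outside a subset of $[0,S]$ of measure at most $C/B$, we have $|f_j^k|\le B$ for all $j$. Where this bound holds,
\[
V(r_j)=O\big(E^{\nu/(\nu+1)}\big)\ \text{ in case (i)},\qquad V(r_j)=O(E/\lambda+\lambda)\ \text{ in case (ii)}.
\]
Hence the potential energy divided by $E$ tends to $0$ in measure. Since $H\geq E/2$, it follows from \eqref{e:wlim} that $\sum_im_i\dot Q_i^2\geq1$ almost everywhere.

Let $I=\frac12\sum_{i=0}^nm_iQ_i^2$. Using \eqref{e:wlim}, Step 2 and $R_j\phi_j=0$, we find
\[
\ddot I=\sum_{i=0}^nm_i\dot Q_i^2-\sum_{j=1}^nR_j\phi_j\geq1\quad\text{on }(0,S).
\]
Therefore
\[
\frac{S^2}4\le I(0)+I(S)-2I(S/2)\le\ell_*^2\sum_im_i,
\]
which contradicts the choice of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:wall}]
Let $\theta=\alpha/2$. For $N>0$ let $\G_N$ be the event that $|w_b(t)|\le N$ and $|M(t)|\le\frac12D(t)+N$ for all $t\le1$ and both $b$. By \eqref{e:mart}, $\PP_x(\G_N^c)\to0$ as $N\to\infty$, uniformly in $x$. Fix $N$ so large that
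\[
e^{-\theta N}+e^{\theta h}\,\PP_x(\G_N^c)^{1/2}\le e^{-\theta/2}\quad\text{for all }x,
\]
and put $A=2(h+2N)$.

Let $E=H(x)$ be large. If $D(1)\le A$ on $\G_N$, then \eqref{e:bal} keeps $H$ in $[E/2,2E]$ up to time $1$, contrary to Lemma \ref{l:wall}. So on $\G_N$ we have $D(1)>A$, and
\[
H(X(1))-E\le h+N-\tfrac12A=-N.
\]
On $\G_N^c$ we use the Cauchy--Schwarz inequality and \eqref{e:mom}. This gives \eqref{e:drift} with $\tau\equiv1$, and Lemma \ref{l:drift} applies.
\end{proof}

\section{Extinction}\label{s:ext}

We return to free ends, and treat the two cases of Theorem \ref{t:ext} in turn.

\begin{proof}[Proof of Theorem \ref{t:ext}(i)]
Put $\kappa=-P\Gamma/n>0$ and $c_i=P/\gamma_0+i\kappa$, so that $c_n=-P/\gamma_n$. We show that the chain can expand forever with velocities close to the $c_i$ on average. For large $R$, start from a point of the open set
\[
O_R=\big\{r_i>R\text{ for }1\le i\le n,\quad |v_i-c_i|<\kappa/16\text{ for }0\le i\le n\big\},
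\]
and let
\[
\zeta=\inf\Big\{t\geq0:\ \min_ir_i(t)\le\frac R2+\frac{\kappa t}2\Big\}.
\]
The decay of $V_i'$ gives $\int_0^\zeta|V_i'(r_i)|\,dt\le CR^{-\varepsilon}$.

Let $z_b$ be the Ornstein--Uhlenbeck process defined by $m_b\,dz_b=-\gamma_bz_b\,dt+dw_b$ and $z_b(0)=0$. Put $z_i=0$ for $0<i<n$. With the convention $V_0'=V_{n+1}'=0$, the functions $y_i=v_i-c_i-z_i$ satisfy
\[
m_i\dot y_i=V_{i+1}'(r_{i+1})-V_i'(r_i)-\one_{\{i\in\{0,n\}\}}\gamma_iy_i.
\]
Hence $|y_i(t)|\le\kappa/8$ for $t\le\zeta$ if $R$ is large.

Almost surely $t^{-1}\int_0^tz_b\,ds\to0$. So for large $R$ the event
\[
\Big\{\Big|\int_0^tz_b\,ds\Big|\le\frac R8+\frac{\kappa t}{16}\ \text{ for all }t\geq0\text{ and both }b\Big\}
\]
has probability at least $1/2$. On this event, for finite $t\le\zeta$,
\[
r_i(t)\geq R+\kappa t-\frac{\kappa t}4-\frac R4-\frac{\kappa t}8=\frac{3R}4+\frac{5\kappa t}8.
\]
This forces $\zeta=\infty$, and then $\liminf_{t\to\infty}r_i(t)/t>0$ for every $i$. By Lemma \ref{l:irr} and the Markov property, the last event has positive probability from every $x\in\X$.

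Suppose that $\pi$ is an invariant probability measure. Then $p:=\PP_\pi\{L(X(t))\to\infty\}>0$. By stationarity and Fatou's lemma, $\pi\{L>N\}\geq p$ for every $N$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ext}(ii)]
Let
\[
Z=L+\frac1{\gamma_n}\sum_{i\geq j}m_iv_i-\frac1{\gamma_0}\sum_{i<j}m_iv_i.
\]
Adding the equations in \eqref{e:sys} gives
\[
Z(X(t))-Z(X(0))=\Gamma\int_0^t|U_j'(r_j)|\,ds+\frac{w_n(t)}{\gamma_n}-\frac{w_0(t)}{\gamma_0}.
\]
Suppose that $\pi$ is an invariant probability measure, and divide by $t$. Under $\PP_\pi$, the left side and the Brownian terms tend to $0$ in probability. Hence so does
\[
\frac1t\int_0^t\min\{1,|U_j'(r_j)|\}\,ds.
\]
This random variable is bounded, and its mean is the positive constant $\int\min\{1,|U_j'|\}\,d\pi$. This is a contradiction.
\end{proof}

\appendix
\section{Proofs for Lemmas in Section \ref{s:prep}}\label{s:app}

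\begin{proof}[Proof of Lemma \ref{l:energy}]
The coefficients are smooth, so there is a unique strong solution up to the time at which it leaves every compact subset of $\X$. Before that time, \eqref{e:bal} is It\^o's formula. Inequality \eqref{e:len} follows from $dL=(v_n-v_0)\,dt$ and
\[
\Lambda|v_n-v_0|\le\Lambda\sqrt\Gamma\,\Big(\sum_b\gamma_bv_b^2\Big)^{1/2}\le\frac14\sum_b\gamma_bv_b^2+\Lambda^2\Gamma.
\]
Since $\langle M\rangle\le D/\alpha$, we have
\[
\exp\Big(\pm\alpha M-\frac\alpha2D\Big)\le\exp\Big(\pm\alpha M-\frac{\alpha^2}2\langle M\rangle\Big).
\]
The right side is a positive local martingale that starts at $1$. The maximal inequality, applied after localization, gives \eqref{e:mart} up to the explosion time.

By \eqref{e:bal} and \eqref{e:len},
\[
W(X(t))\le W(x)+C_\Lambda t+M(t)-\tfrac12D(t).
\]
So $W(X(t))$ is almost surely bounded above on bounded time intervals, and there is no explosion. The last two displays give \eqref{e:mom} for $\theta=\alpha$. Jensen's inequality gives it for smaller $\theta$.
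\end{proof}

\begin{proof}[Proof of Lemma \ref{l:irr}]
\emph{Step 1: the strong Feller property.}
Let $F$ be the drift vector field of \eqref{e:sys}. Put $\partial_{q_i}=\partial_{r_i}-\partial_{r_{i+1}}$, where a term is omitted if the corresponding bond does not exist. The fields $\partial_{q_i}$ and $\partial_{v_i}$ span the tangent space of $\X$.

Near a given point, let $\mathcal M$ be the smallest module over the smooth functions that contains $\partial_{v_0},\partial_{v_n}$ and is closed under brackets with $F$ and with its own elements. Modulo $\partial_{v_i}$ we have $[\partial_{v_i},F]=\partial_{q_i}$. For $i<n$ and $k\geq2$, modulo $\partial_{v_0},\dots,\partial_{v_i}$ we have
\[
(\operatorname{ad}\partial_{q_i})^{k-1}F=\pm\,m_{i+1}^{-1}\,U_{i+1}^{(k)}(r_{i+1})\,\partial_{v_{i+1}}.
\]
By Assumption \ref{a:basic}(1) and induction on $i$, the module $\mathcal M$ contains all the $\partial_{q_i}$ and $\partial_{v_i}$ in a small enough neighborhood of the point.

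This is the parabolic H\"ormander condition. It implies that for $t>0$ the kernel $\mathcal P_t(x,dy)$ has a density that is smooth in $(x,y)$; see \cite{IK}. By Scheff\'e's lemma, $\mathcal P_t$ is strong Feller.

\smallskip
\noindent\emph{Step 2: reduction to equal temperatures.}
Fix $x$, $t>0$ and an open set $O$. Consider the continuous paths $w=(w_0,w_n)$ with $w(0)=0$ for which the solution from $x$ exists on $[0,t]$ and ends in $O$. The noise is additive, so these paths form an open set in the uniform norm. The law of $w$ has full support. Hence $\mathcal P_t(x,O)>0$ if and only if this set of paths is nonempty.

This condition does not involve the temperatures. For free ends, it is also unchanged when the same term $\Lambda r$ is added to every potential, because that amounts to replacing $w$ by $(w_0+\Lambda t,\,w_n-\Lambda t)$. To study the positivity of $\mathcal P_t(x,O)$, we may thus assume that $T_0=T_n=T$ and, for free ends, that Assumption \ref{a:pers} holds.

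The Gibbs measure $\mu\propto e^{-H/T}dx$ is then a probability measure with full support, and it is invariant. Indeed, invariance is classical for globally Lipschitz forces. By modifying the potentials outside large compact sets, we get $\mu\mathcal P_t\le\mu$ in our case. Equality holds because there is no explosion.

\smallskip
\noindent\emph{Step 3: irreducibility.}
Fix an integer $d\geq1$ and a nonempty open set $O$. Let
\[
\mathcal N=\{x:\ \mathcal P_{kd}(x,O)=0\text{ for all }k\geq1\},\qquad \varphi(x)=\mathcal P_d(x,\mathcal N).
\]
The Markov property gives $\varphi\geq\one_{\mathcal N}$. Since $\mu$ is invariant, $\varphi=\one_{\mathcal N}$ holds $\mu$-almost everywhere. The function $\varphi$ is continuous, $\mu$ has full support and $\X$ is connected. Therefore $\varphi\equiv0$ or $\varphi\equiv1$.

If $\varphi\equiv1$, then $\mu(\mathcal N)=1$, and $\mu(O)=\int\mathcal P_d(x,O)\,\mu(dx)=0$, which is false. Hence $\varphi\equiv0$ and $\mathcal N$ is empty. By Step 2, the same holds for the original parameters.

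A strong Feller chain that reaches every nonempty open set with positive probability from every point is $\psi$-irreducible, and its compact sets are petite \cite[Proposition 6.1.5 and Theorem 6.2.5]{MT}. This applies to $(X(kd))_{k\geq0}$ for every $d$. If $(X(k))_{k\geq0}$ had period $d>1$, then $(X(kd))_{k\geq0}$ would have two disjoint nonempty absorbing sets, contrary to its irreducibility.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:drift}]
Put $\V=e^{\theta W}$, $f=\V^{1/2}$, $\eta=\theta/4$ and $\K=\{H\le E_1\}$. The set $\K$ is compact, and by increasing $E_1$ we may assume that it is nonempty. Let $\sigma_\K$ be the first integer $k\geq0$ with $X(k)\in\K$, and define
\[
\hat\V(x)=\E_x\sum_{k=0}^{\sigma_\K}e^{\eta k}f(X(k)).
\]
Clearly $\hat\V\geq f\geq1$. We first show that $\hat\V\le C\V$.

By \eqref{e:mom}, \eqref{e:comp} and the bound on $\tau$,
\begin{equation}\label{e:block}
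\E_x\sum_{k<\tau(x)}e^{\eta k}f(X(k))\le\tau(x)\,e^{(\eta+\theta C_\Lambda/2)\tau(x)}f(x)\le C\V(x).
\end{equation}
Define stopping times by $s_0=0$ and $s_{j+1}=s_j+\tau(X(s_j))$. Let $J$ be the first $j$ with $X(s_j)\in\K$, and set
\[
e_j=\E_x\big[e^{\eta s_j}\V(X(s_j))\,\one_{\{J\geq j\}}\big].
\]
The strong Markov property and \eqref{e:drift} give $e_{j+1}\le e^{-\eta}e_j$. In particular $J<\infty$ almost surely. Since $\sigma_\K\le s_J$, we can split the sum defining $\hat\V$ at the times $s_j$ and use \eqref{e:block}. This gives
\[
\hat\V(x)\le C\sum_{j\geq0}e_j\le C\V(x).
\]

Outside $\K$ we have $\hat\V=f+e^\eta\mathcal P_1\hat\V$. On $\K$, the function $\mathcal P_1\hat\V\le C\mathcal P_1\V$ is bounded by \eqref{e:mom}. Therefore
\[
\mathcal P_1\hat\V\le e^{-\eta}\hat\V+C\one_\K.
\]
We now use the geometric ergodic theorem \cite[Theorem 15.0.1]{MT}. Consider a $\psi$-irreducible aperiodic chain that satisfies this inequality, with $\K$ petite and $1\le\hat\V<\infty$. The theorem says that it has a unique invariant probability measure $\pi^*$, that $\pi^*(\hat\V)<\infty$, and that for some $c>0$
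\[
\sup_{|g|\le\hat\V}|\mathcal P_kg(x)-\pi^*(g)|\le C\hat\V(x)e^{-ck}.
\]
Its hypotheses hold by Lemma \ref{l:irr}.

For every $s>0$ the measure $\pi^*\mathcal P_s$ is invariant for $\mathcal P_1$, and so it equals $\pi^*$. Thus $\pi^*$ is the unique invariant probability measure of the process. If $|g|\le f$ and $0\le s\le1$, then $|\mathcal P_sg|\le Cf\le C\hat\V$ by \eqref{e:mom}. Writing $t=k+s$, we obtain
\[
|\mathcal P_tg(x)-\pi^*(g)|\le C\V(x)e^{-ct}.
\]
Finally, \eqref{e:comp} gives $f\geq e^{\theta H/4}$ and $\V\le Ce^{\theta_2H}$ for some $\theta_2>0$. So Definition \ref{d:pers} holds with $\theta_1=\theta/4$.
\end{proof}

\end{document}
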